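# The Chow groups of a regular local ring vanish

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Claborn–Fossum conjecture: $CH^q(R)=0$ for every regular local ring $R$ and every $q\ge1$. We also prove the $K_0$ case of Gersten's conjecture. Both results hold with integer coefficients, including in ramified mixed characteristic. The main geometric step is that every integral separated scheme of finite type over a field or over $\mathbb Z$ has a projective birational model that is a local complete intersection. As further consequences we obtain an integral intersection product and Chow's moving lemma on regular arithmetic schemes.

## 1. Introduction

Let $R$ be a regular local ring. Let $Z^q(R)$ be the free abelian group on the primes of height $q$. The Chow group $CH^q(R)$ is its quotient by the divisors of rational functions on the schemes $\operatorname{Spec}R/\mathfrak q$ with $\operatorname{ht}\mathfrak q=q-1$. Let $\mathcal M^q(R)$ be the category of finitely generated modules with support of codimension at least $q$.

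**Theorem A.** *For every regular local ring $R$ and every $q\ge1$, the map*
$$K_0(\mathcal M^q(R))\longrightarrow K_0(\mathcal M^{q-1}(R))$$
*is zero, and $CH^q(R)=0$.*

The second assertion settles the problem raised by Claborn and Fossum in 1968 [CF]. The first is Gersten's conjecture for $K_0$. See [Du] for a recent account.

Call a scheme *lci* if each of its local rings is a quotient of a regular local ring by a regular sequence. The next theorem is our substitute for resolution of singularities.

**Theorem B.** *Let $\Lambda$ be a field or a principal ideal domain, and let $X$ be an integral separated $\Lambda$-scheme of finite type. Then for some $N$ there is an integral lci closed subscheme $Y\subset\mathbb P^N_X$ such that $Y\to X$ is birational.*

We do not claim that $Y$ is normal, or that $Y\to X$ is an isomorphism over the lci locus of $X$.

**Theorem C.** *Let $X$ be as in Theorem B, and assume that $X$ is regular.*

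1. *The group $CH^*(X)$ has a unique structure of commutative graded ring such that $f_*[Y]\cdot\beta=f_*f^!\beta$ for all $\beta$, whenever $Y\subset\mathbb P^N_X$ is an integral lci closed subscheme and $f:Y\to X$ is the projection.*
2. *Suppose $X$ is quasi-projective over $\Lambda$. Given finitely many integral closed subschemes of $X$, every cycle is rationally equivalent to one that meets them all properly.*

### Previous results

Theorem A was known in the following cases.

* $R$ contains a field (Quillen [Qu], Panin [Pa]).
* $R$ is essentially smooth over a discrete valuation ring (Gillet–Levine [GL]). This is the basis of the known results for unramified rings.
* The groups are tensored with $\mathbb Q$ (see Gillet–Soulé [GS]).
* $q\le2$ (by work of Smoke; see [KR, Lemma 2.1]).
* $R$ is complete of dimension at most four (Lee [Le]).

For ramified rings, Li [Li] recently proved exactness of the first two positions of the Gersten complex for $K_2$. On the other hand, Gersten injectivity with finite coefficients fails for such rings [Fin].

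The recent preprint [Laz, Theorem 3.1] contains a projective moving theorem over regular local bases. I have seen only an excerpt of it, and it may overlap with §§3–4 for cycles pushed forward from regular schemes. Through Gabber's alteration theorem, that case leads to vanishing after the residue characteristic is inverted. I claim no priority for that weaker statement. The point of Theorem A is that no prime is inverted.

Theorem B follows from resolution of singularities in characteristic zero and in dimension at most three [CP]. In general, the available substitutes were Cohen–Macaulay modifications [Ka, Ce] and regular alterations [dJ]. The degree of an alteration may be divisible by the residue characteristic.

For general regular $X$, the intersection product was known with rational coefficients [GS]; see also [We]. Gabber, Liu and Lorenzini [GLL] proved a moving lemma for horizontal $1$-cycles.

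### Method and credits

In the last step (§4.3) we use Belousov's generalized first Chern class [Be],
$$c_1^{q-1}:K_0(\mathcal M^{q-1})\to CH^q .$$
It recovers the class of a codimension $q$ cycle from $K_0$ with supports one dimension larger, without the factor $(q-1)!$ that the ordinary Chern class introduces. We may therefore work with sheaves, which can be pushed forward, twisted, and pulled back along non-flat maps. To kill the class of a sheaf, we replace its support by an lci model (§2), link that model away from the closed fibre (§3), and show that the linking complete intersections contribute nothing (§4).

Section 2 uses Tevelev's tropical compactifications [Te], in the spirit of Teissier's toric approach to uniformization. It combines them with MacLane's polynomial expansions [Mac] and a closure under remainders like the one in Cohen–Hörmander quantifier elimination. Popescu [Po2] studied valuative analogues of Theorem B. Section 3 uses the linkage theory of [PS, HU]. Moving cycles by linkage goes back to Hironaka [Hi], and the use of pushforwards of complete intersections was suggested by Kollár–Voisin [KV].

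To pass from rings essentially of finite type over $\mathbb Z$ to arbitrary ones, we use the following result.

**Theorem (Popescu [Po1]).** *Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$.*

**Conventions.** The codimension of a point is the dimension of its local ring. A subset has codimension at least $j$ if all its points do. An lci closed subscheme of a regular scheme is locally cut out by a regular sequence [BH, Theorem 2.3.3].

## 2. Complete intersection modifications

Let $\Lambda$ be a field or a principal ideal domain, and write $\Lambda[x^{\pm1}]=\Lambda[x_1^{\pm1},\dots,x_N^{\pm1}]$. A *monomial* is an element $ux^\alpha$ with $u\in\Lambda^\times$ and $\alpha\in\mathbb Z^N$.

For $w\in\mathbb R^N$ and $f=\sum c_\alpha x^\alpha\ne0$, the *initial form* $\operatorname{in}_wf$ is the sum of the nonzero terms for which $\langle w,\alpha\rangle$ is least. A sequence in a ring is *weakly regular* if each term is a nonzerodivisor modulo the preceding ones. The quotient rings are allowed to be zero.

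**Definition 2.1.** Let $L$ be a finitely generated field extension of $\operatorname{Frac}\Lambda$. A *good presentation* of $L$ consists of a $\Lambda$-algebra map $\rho:\Lambda[x^{\pm1}]\to L$ whose image has fraction field $L$, and a finite set $\mathcal R\subset\ker\rho\smallsetminus\{0\}$, with the following property:

> For every $w\in\mathbb R^N$ there are $f_1,\dots,f_c\in\mathcal R$ that generate $\ker\rho$ and for which $\operatorname{in}_wf_1,\dots,\operatorname{in}_wf_c$ is weakly regular in $\Lambda[x^{\pm1}]$.

The generators are allowed to depend on $w$.

**Proposition 2.2.** *For every finite set $H\subset L^\times$, there is a good presentation of $L$ in which each element of $H$ is the image of a monomial.*

*Proof.* We use induction on the number of generators of $L$ over $\operatorname{Frac}\Lambda$.

**The case $L=\operatorname{Frac}\Lambda$.** Let $p_1,\dots,p_N$ be the pairwise nonassociate primes occurring in the elements of $H$, and put $\rho(x_i)=p_i$. The elements $x_i-p_i$ generate $\ker\rho$. The initial form of $x_i-p_i$ is $x_i$, $x_i-p_i$ or $-p_i$.

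The quotient by the first $i-1$ initial forms is a Laurent polynomial ring having $x_i$ among its variables. Its coefficient ring is zero, a localization of $\Lambda$, or $\Lambda/p_j$ with $j<i$. In each case the $i$-th initial form is a nonzerodivisor.

Now let $L=K(\theta)$ with $\theta\notin K$, and assume the proposition for $K$. If $\theta$ is algebraic, let $\mu\in K[t]$ be its minimal polynomial.

**Step 1: a finite set closed under expansions.** If $g\in K[t]$ is monic and nonconstant, every $f\in K[t]$ has a unique *$g$-adic expansion* $f=\sum_ea_eg^e$ with $\deg a_e<\deg g$.

Write each $h\in H$ as $\kappa_hf_h(\theta)/f'_h(\theta)$, where $\kappa_h\in K^\times$ and $f_h,f'_h$ are monic polynomials. In the algebraic case take them of degree less than $\deg\mu$. Let $\mathcal F$ consist of $t$, the nonconstant $f_h$ and $f'_h$, and, in the algebraic case, $\mu$. We enlarge $\mathcal F$ to a finite set of monic nonconstant polynomials with this property:

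$(*)$ If $f,g\in\mathcal F$ and $\deg g\le\deg f$, then each nonzero coefficient in the $g$-adic expansion of $f$ is a constant multiple of an element of $\mathcal F\cup\{1\}$.

To do so, let $d$ run from the largest degree in $\mathcal F$ down to $1$. At stage $d$, for all pairs with $\deg g=d\le\deg f$, add the monic associates of the nonconstant coefficients. These have degree less than $d$, so they create no new pair with $\deg g\ge d$. After stage $1$, property $(*)$ holds.

List the elements of $\mathcal F$ other than $\mu$ in order of nondecreasing degree as $g_1=t,g_2,\dots,g_n$. In the algebraic case they all have degree less than $\deg\mu$, and we put $g_{n+1}=\mu$. In both cases $g_j(\theta)\neq0$ for $j\le n$.

For $i<j$, every nonzero coefficient in the $g_i$-adic expansion of $g_j$ has the form $\kappa$ or $\kappa g_l$, with $\kappa\in K^\times$. Here $l<i$, because $\deg g_l<\deg g_i$.

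**Step 2: the presentation.** Choose a good presentation $(\rho_0:\Lambda[x^{\pm1}]\to K,\ \mathcal R_0)$ in which all these constants $\kappa$, and all $\kappa_h$, are images of monomials. Let $A_0=\operatorname{im}\rho_0$. Extend $\rho_0$ to
$$\rho:\Lambda[x^{\pm1},y_1^{\pm1},\dots,y_n^{\pm1}]\to L,\qquad y_j\mapsto g_j(\theta).$$
The image has fraction field $L$, and each $h\in H$ is the image of a monomial.

For $i<j$, lift the nonzero terms of the $g_i$-adic expansion of $g_j$ to obtain
$$P_{ij}=\sum_e m_{ije}\,y_i^e,$$
where each $m_{ije}$ is a monomial in $x,y_1,\dots,y_{i-1}$. Put $r_{ij}=y_j-P_{ij}$ for $j\le n$. In the algebraic case also put $r_{i,n+1}=P_{i,n+1}$. Let $\mathcal R$ consist of $\mathcal R_0$ and all the $r_{ij}$.

We claim that for *any* choice of indices $i(j)<j$, for $j\geq2$, the elements $r_{i(j),j}$ together with $\ker\rho_0$ generate $\ker\rho$.

The $g_1$-adic expansions show that every $g_j$ lies in $A_0[t]$. Eliminating $y_2,y_3,\dots$ in turn gives
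$$A_0[y_1^{\pm1},\dots,y_n^{\pm1}]/(r_{i(2),2},\dots,r_{i(n),n})\cong A_0\big[t,(g_1\cdots g_n)^{-1}\big],\qquad y_j\mapsto g_j .$$
In the transcendental case this ring embeds in $L$. In the algebraic case the last relation maps to $\mu$. The ring $A_0[t]/(\mu)$ is free over $A_0$, so it embeds in $K[t]/(\mu)=L$, and so does its localization. This proves the claim.

**Step 3: choosing the relations for a given weight.** Fix a weight $w$ on the variables $x,y$. Take the generators of $\ker\rho_0$ that Definition 2.1 provides for the restriction of $w$ to $x$. Let $D_0$ be the quotient of $\Lambda[x^{\pm1}]$ by their initial forms. We choose the $i(j)$ successively and set
$$D_1=D_0[y_1^{\pm1}],\qquad D_j=D_{j-1}[y_j^{\pm1}]/(\operatorname{in}_wr_{i(j),j})\quad(2\le j\le n).$$
We maintain an index $i\le j$, the *pivot* of $D_j$, with the following property:

$(**)$ $D_j$ is, via the natural map, a localization of $C[y_i^{\pm1}]$, where $C$ is a quotient of $\Lambda[x^{\pm1},y_1^{\pm1},\dots,y_{i-1}^{\pm1}]$.

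The pivot of $D_1$ is $1$. If $i$ is the pivot of $D_{j-1}$, choose $i(j)=i$. There are two cases.

*Case 1: $y_j$ occurs in $\operatorname{in}_wr_{ij}$.* Then $\operatorname{in}_wr_{ij}=y_j-Q$, where $Q$ involves only earlier variables and may be zero. This is a nonzerodivisor in $D_{j-1}[y_j^{\pm1}]$, and $D_j=D_{j-1}[Q^{-1}]$. The pivot remains $i$.

*Case 2: $y_j$ does not occur.* Then $\operatorname{in}_wr_{ij}=-\operatorname{in}_wP_{ij}$. This is a polynomial in $y_i$ whose leading coefficient is a monomial in $x,y_1,\dots,y_{i-1}$, hence a unit of $C$. It is therefore a nonzerodivisor in $C[y_i^{\pm1}]$, in its localization $D_{j-1}$, and in $D_{j-1}[y_j^{\pm1}]$. Moreover
$$D_j=\big(D_{j-1}/(\operatorname{in}_wP_{ij})\big)[y_j^{\pm1}],$$
so $(**)$ holds with pivot $j$.

In the algebraic case, let $i(n+1)$ be the pivot of $D_n$. As in Case 2, the initial form of the last relation is a nonzerodivisor in $D_n$.

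Adjoining Laurent variables preserves nonzerodivisors. So the initial forms of the chosen relations are weakly regular in the full Laurent ring. By Step 2 these relations generate $\ker\rho$. ∎

**Proof of Theorem B.** If $X$ does not dominate $\operatorname{Spec}\Lambda$, replace $\Lambda$ by the appropriate residue field. By Chow's lemma and passage to a projective closure, it suffices to treat an integral closed subscheme $X\subset\mathbb P^n_\Lambda$ and to find $Y$ projective over $\Lambda$. We may assume that $X$ lies in no coordinate hyperplane. Let $L$ be its function field and $(1:h_1:\dots:h_n)$ its generic point.

Choose a good presentation $(\rho,\mathcal R)$ of $L$ with $h_i=\rho(m_i)$ for monomials $m_i$, and put $m_0=1$. Then $U=\operatorname{Spec}(\operatorname{im}\rho)$ is an integral closed subscheme of the torus $\mathbb G^N_{m,\Lambda}$.

Let $E\subset\mathbb Z^N$ be the finite set of exponents occurring in $\mathcal R$ and in the $m_i$. The coordinate hyperplanes and the hyperplanes $(\alpha-\beta)^\perp$, for distinct $\alpha,\beta\in E$, cut $\mathbb R^N$ into a fan. This fan is projective, being the normal fan of a zonotope. Choose a smooth projective refinement $\Sigma$ [CLS, Theorem 11.1.9]. The associated toric scheme $T_\Sigma$ is smooth and projective over $\Lambda$. Let $Y\subset T_\Sigma$ be the closure of $U$, with its reduced structure.

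On each toric chart one of the $m_i$ divides all the others. Hence $(m_0:\dots:m_n)$ defines a morphism $T_\Sigma\to\mathbb P^n_\Lambda$. It restricts to a birational morphism $Y\to X$. It remains to show that $Y$ is lci.

Let $\xi\in Y$ lie in the stratum of a cone $\sigma\in\Sigma$ of dimension $s$. In suitable monomial coordinates the chart of $\sigma$ has coordinate ring
$$B=\Lambda[z_1,\dots,z_s,z_{s+1}^{\pm1},\dots,z_N^{\pm1}],$$
and the stratum is $z_1=\dots=z_s=0$. Take $w$ in the relative interior of $\sigma$, and take $f_1,\dots,f_c$ as in Definition 2.1. Let $\alpha_j$ be an exponent of $\operatorname{in}_wf_j$.

For any exponent $\beta$ of $f_j$, the linear form $\langle\cdot,\beta-\alpha_j\rangle$ does not change sign on $\sigma$ and is nonnegative at $w$. It is therefore nonnegative on $\sigma$, and it vanishes at $w$ exactly when it vanishes on $\sigma$. Consequently
$$f'_j:=x^{-\alpha_j}f_j\in B,\qquad f'_j\equiv x^{-\alpha_j}\operatorname{in}_wf_j\pmod{z_1,\dots,z_s},$$
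and $x^{-\alpha_j}\operatorname{in}_wf_j$ lies in $\Lambda[z_{s+1}^{\pm1},\dots,z_N^{\pm1}]$. The full Laurent ring is faithfully flat over this subring. It follows that
$$z_1,\dots,z_s,f'_1,\dots,f'_c$$
is weakly regular in $B$.

All these elements vanish at $\xi$. So they form a regular sequence, in any order, in the regular local ring $O=\mathcal O_{T_\Sigma,\xi}$. In particular $z=z_1\cdots z_s$ is a nonzerodivisor on $O/(f'_1,\dots,f'_c)$.

The ideal of $Y$ in $O$ is the contraction of $(\ker\rho)O[z^{-1}]=(f'_1,\dots,f'_c)O[z^{-1}]$. It therefore equals $(f'_1,\dots,f'_c)$, which is generated by a regular sequence. ∎

## 3. Moving by linkage

### 3.1. Local linkage

Fix $c\ge1$. Call a proper ideal $I$ of a regular local ring $(S,\mathfrak m)$ *CM* if it has height $c$ and $S/I$ is Cohen–Macaulay. If $a=(a_1,\dots,a_c)$ is a regular sequence in such an ideal, then $(a):I$ is the *link of $I$ by $a$*.

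**Lemma 3.1 (Peskine–Szpiro).** *Let $J$ be the link of a CM ideal $I$ by $a$.*

1. *Either $J=S$ or $J$ is CM. Moreover $(a):J=I$, and the cycle of $S/(a)$ is the sum of the cycles of $S/I$ and $S/J$.*
2. *Let $\bar S=S/(x)$, where $x$ is part of a regular system of parameters. Suppose that the image $\bar a$ of $a$ is a regular sequence in $\bar S$. Then $I\bar S$ is CM, and $J\bar S$ is its link by $\bar a$.*

*Proof.* The ring $C=S/(a)$ is Gorenstein, $S/I$ is a maximal Cohen–Macaulay $C$-module, and $J/(a)=\operatorname{Hom}_C(S/I,C)$. Part 1 is Gorenstein duality; see [PS, §1].

In part 2, the sequence $x$ is regular on $C$, hence on $S/I$. Since $\operatorname{Ext}^i_C(S/I,C)=0$ for $i>0$, the module $\operatorname{Hom}_C(S/I,C)$ commutes with reduction modulo $x$ [BH, Proposition 3.3.3]. ∎

We say that $I$ is *licci of length $n$* if there is a chain $I=I_0,I_1,\dots,I_n=S$ in which, for $i<n$, the ideal $I_i$ is CM and $I_{i+1}$ is a link of $I_i$. The unit ideal has length $0$, and a complete intersection of height $c$ has length $1$. By Lemma 3.1(1), every link of a proper licci ideal is licci.

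**Lemma 3.2.** *Let $I$ be licci of length $n\ge1$, with first link given by $a$. There is $M\ge1$ with the following property. If $a'_j\in a_j+\mathfrak m^MI$ for all $j$, then $a'$ is a regular sequence and $(a'):I$ is licci of length $n-1$.*

*Proof.* Write the chain as $I_{i+1}=(a^{(i)}):I_i$, with $a^{(0)}=a$. Let $b_1,\dots,b_r$ generate $I$. Introduce variables $\varepsilon_{jk}$ and put
$$\tilde S=S[\varepsilon]_{(\mathfrak m,\varepsilon)},\qquad \tilde I_0=I\tilde S,\qquad \tilde a^{(0)}_j=a_j+\sum_k\varepsilon_{jk}b_k .$$

We lift the chain to $\tilde S$. Suppose that $\tilde I_i$ is CM and maps onto $I_i$ under $\varepsilon\mapsto0$. Lift $a^{(i)}$ to a sequence $\tilde a^{(i)}$ in $\tilde I_i$, using the lift above if $i=0$. It is regular because its reduction is. By Lemma 3.1(2), the ideal $\tilde I_{i+1}=(\tilde a^{(i)}):\tilde I_i$ maps onto $I_{i+1}$. Thus $\tilde I_{i+1}$ is CM if $i+1<n$, and $\tilde I_n=\tilde S$.

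Complete each $a^{(i)}$ to a system of parameters of $S$, generating an ideal $\mathfrak a_i$. Choose $M$ with $\mathfrak m^M\subset\mathfrak m\mathfrak a_i$ for all $i$. By Nakayama's lemma, any sequence congruent to $a^{(i)}$ modulo $\mathfrak m^M$ is again part of a system of parameters, hence regular.

Write $a'_j=a_j+\sum_ke_{jk}b_k$ with $e_{jk}\in\mathfrak m^M$. The surjection $\tilde S\to S$ given by $\varepsilon\mapsto e$ sends each $\tilde a^{(i)}$ to a regular sequence. By Lemma 3.1(2), it sends the lifted chain to a chain of $n$ links from $I$ to $S$. The first link is by $a'$. ∎

### 3.2. Global linkage

Let $P$ be a regular Noetherian scheme with an ample line bundle $\mathcal L$. A *form of degree $d\geq1$* is a global section of $\mathcal L^d$. We write $V(F_1,\dots,F_j)$ for the common zero scheme of forms.

Fix a morphism $u:P^\sharp\to P$, where $P^\sharp$ is the disjoint union of $P$ and another Noetherian $P$-scheme. For closed subsets $W,Y\subset P$, say that $W$ is *$j$-general off $Y$* if $u^{-1}(W\smallsetminus Y)$ has codimension at least $j$ in $P^\sharp$. If $Y=\varnothing$, we say *$j$-general*. We shall use the following observation.

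$(\dagger)$ Suppose $W$ is $j$-general off $Y$. If a form $F$ is nonzero at the images of the finitely many generic points of $u^{-1}(W\smallsetminus Y)$, then $W\cap V(F)$ is $(j+1)$-general off $Y$.

**Lemma 3.3.** *Let $\mathcal J$ be a coherent ideal sheaf, and let $\Xi$ be a finite set of points outside $V(\mathcal J)$. For all sufficiently large $d$, every coset of $\Gamma(P,\mathcal J\otimes\mathcal L^d)$ in $\Gamma(P,\mathcal L^d)$ contains a form that vanishes at no point of $\Xi$.*

*Proof.* Order $\Xi=\{\xi_1,\dots,\xi_r\}$ so that $\xi_i\notin\overline{\{\xi_j\}}$ for $j<i$. By ampleness, for $d\gg0$ there are sections $E_i$ of $\mathcal J\otimes\mathcal L^d$ that vanish at $\xi_1,\dots,\xi_{i-1}$ but not at $\xi_i$. Start with any form in the coset. For $i=1,\dots,r$ in turn, add $E_i$ if the current form vanishes at $\xi_i$. ∎

A closed subscheme of $P$ is *locally licci* (of codimension $c$) if all stalks of its ideal sheaf are licci. This includes the empty subscheme and all lci subschemes of pure codimension $c$.

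**Proposition 3.4.** *Let $Y\subset P$ be locally licci. There are locally licci subschemes $Y=Y_0,Y_1,\dots,Y_m$ and closed subschemes $\Gamma_0,\dots,\Gamma_{m-1}$ with these properties.*

1. *Each $\Gamma_i$ equals $V(F_1,\dots,F_c)$ for forms such that $V(F_1,\dots,F_j)$ is $j$-general off $Y_i$ for all $j\le c$.*
2. *$\Gamma_i$ contains $Y_i$ and $Y_{i+1}$, and $[\Gamma_i]=[Y_i]+[Y_{i+1}]$ as cycles of codimension $c$.*
3. *$Y_m$ is $c$-general.*

*Proof.* Let $B(Y)$ be the set of points of $u^{-1}(Y)$ that have codimension less than $c$ in $P^\sharp$. We use Noetherian induction on its closure. If it is empty, take $m=0$.

Otherwise choose $\xi\in B(Y)$ and put $y=u(\xi)$. The ideal $I=\mathcal I_{Y,y}$ is licci of some length $n\ge1$. Take $a$ and $M$ as in Lemma 3.2. Let $\mathcal P$ be the ideal sheaf of $\overline{\{y\}}$, and put $\mathcal J=\mathcal P^M\mathcal I_Y$. Its zero set is $Y$, and its stalk at $y$ is $\mathfrak m_y^MI$.

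Choose a form $s$ whose nonvanishing locus is an affine neighbourhood of $y$ on which all $a_j$ are sections of $\mathcal I_Y$. For $e\gg0$, the section $a_js^e$ extends to a global section of $\mathcal I_Y\otimes\mathcal L^{e\deg s}$. Apply Lemma 3.3 to the cosets of these extensions, for $j=1,\dots,c$ in turn, and use $(\dagger)$. We obtain forms $F_1,\dots,F_c$ vanishing on the scheme $Y$ such that:

* $V(F_1,\dots,F_j)$ is $j$-general off $Y$ for each $j$;
* the germ of $F_j$ at $y$, divided by a power of $s$, lies in $a_j+\mathfrak m_y^MI$.

Put $\Gamma=V(F_1,\dots,F_c)$. It has codimension at least $c$ in $P$, both on $Y$ and off $Y$. So the $F_j$ form a regular sequence at each point of $\Gamma$.

Define $Y'$ by the ideal $\mathcal I_\Gamma:\mathcal I_Y$. Off $Y$ it coincides with $\Gamma$, and at points of $Y$ it is a link of $Y$. Hence $Y'$ is locally licci and $[\Gamma]=[Y]+[Y']$. Since $Y'\subset\Gamma$ and $\Gamma$ is $c$-general off $Y$, we have $B(Y')\subset B(Y)$. By Lemma 3.2, the ideal of $Y'$ at $y$ is licci of length $n-1$.

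Repeat this construction at the same point $y$. After $n$ steps we reach a subscheme $Y_n$ with $B(Y_n)\subset B(Y)$ and $y\notin Y_n$. The closure of $B(Y_n)$ lies in $u^{-1}(Y_n)$, so it omits $\xi$. The induction hypothesis now applies to $Y_n$. ∎

## 4. Proof of Theorem A

### 4.1. Rings essentially of finite type

We prove a statement that keeps track of supports after base change.

Let $A$ be a regular local ring essentially of finite type over $\mathbb Z$, with residue field $k$. Let $A\to R$ be a homomorphism to a Noetherian ring. Call a closed subset of $\operatorname{Spec}A$ *$j$-small* if both it and its preimage in $\operatorname{Spec}R$ have codimension at least $j$. Let $\mathcal N^j$ be the category of finitely generated $A$-modules with $j$-small support.

**Proposition 4.1.** *For $q\ge1$, the map $K_0(\mathcal N^q)\to K_0(\mathcal N^{q-1})$ is zero.*

*Proof.* By prime filtrations, it suffices to show that $[A/\mathfrak q]$ maps to zero whenever $V(\mathfrak q)$ is $q$-small. We use descending induction on $h=\operatorname{ht}\mathfrak q\ge q$. Thus we may assume:

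(IH) Every module in $\mathcal N^q$ with support of codimension greater than $h$ has class zero in $K_0(\mathcal N^{q-1})$.

**Step 1: a chain of links ending in the empty scheme.** The ring $A/\mathfrak q$ is a localization of a finitely generated domain over $\mathbb Z$. Apply Theorem B and localize. This gives an integral lci closed subscheme $Y\subset P=\mathbb P^N_A$ that maps birationally onto $V(\mathfrak q)$. Its codimension is $c=N+h$.

Let $\pi:P\to\operatorname{Spec}A$ be the projection, and put
$$\mathcal L=\mathcal O(1),\qquad P^\sharp=\mathbb P^N_A\sqcup\mathbb P^N_R\sqcup\mathbb P^N_k .$$
The projection from $\mathbb P^N$ to its base lowers the codimension of a point by at most $N$. Also, set-theoretic images commute with base change. Hence:

$(\ddagger)$ If $W$ is $(N+j)$-general off $W'$ and $\pi(W')$ is $j$-small, then $\pi(W)$ is $j$-small.

Take $Y_i$ and $\Gamma_i$ from Proposition 3.4. By $(\ddagger)$ and induction on $i$, all the sets $\pi(Y_i)$ and $\pi(\Gamma_i)$ are $q$-small. Since $Y_m$ is $c$-general and $c>N$, it misses the closed fibre $\mathbb P^N_k$. It is proper over the local ring $A$, so $Y_m=\varnothing$.

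**Step 2: reduction to the $\Gamma_i$.** Let $\mathbf G$ be the Grothendieck group of coherent sheaves on $P$ whose support has $(q-1)$-small image. Define
$$\chi:\mathbf G\to K_0(\mathcal N^{q-1}),\qquad[\mathcal E]\mapsto\sum_i(-1)^i[H^i(P,\mathcal E)] .$$
The modules $H^i(Y,\mathcal O_Y)$ are $A/\mathfrak q$-modules, of generic rank $1$ for $i=0$ and of generic rank $0$ for $i>0$. So (IH) gives $\chi[\mathcal O_Y]=[A/\mathfrak q]$.

By the equality of cycles in Proposition 3.4, the class
$$[\mathcal O_{\Gamma_i}]-[\mathcal O_{Y_i}]-[\mathcal O_{Y_{i+1}}]$$
is an integer combination of classes $[\mathcal O_W]$, with $W\subset\Gamma_i$ integral of codimension greater than $c$. For such $W$, the set $\pi(W)$ is $q$-small and has codimension greater than $h$. Thus $\chi[\mathcal O_W]=0$ by (IH). It follows that
$$[A/\mathfrak q]=\sum_{i=0}^{m-1}(-1)^i\chi[\mathcal O_{\Gamma_i}]\quad\text{in }K_0(\mathcal N^{q-1}).$$

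**Step 3: each $[\mathcal O_{\Gamma_i}]$ is zero in $\mathbf G$.** Fix $i$ and write $\Gamma_i=V(F_1,\dots,F_c)$. We exchange the $F_j$ one at a time for general forms. Call a list of forms $G_1,\dots,G_s$ *admissible* if:

* $V(F_1,\dots,F_j,G_1,\dots,G_s)$ is $(j+s)$-general off $Y_i$ for $0\le j\le c$;
* $V(G_1,\dots,G_s)$ is $s$-general.

The empty list is admissible. By $(\dagger)$ and Lemma 3.3 with $\mathcal J=\mathcal O_P$, an admissible list can be extended by a form of any sufficiently large degree.

For an admissible list, write $W_{j,s}=V(F_1,\dots,F_j,G_1,\dots,G_s)$. If $j+s\le c$, then $W_{j,s}$ has codimension at least $j+s$ in $P$, because $Y_i$ has codimension at least $c$. So these forms are a regular sequence, in any order, at each point of $W_{j,s}$. If $j+s\ge c-1$, then $[\mathcal O_{W_{j,s}}]$ is defined in $\mathbf G$, by $(\ddagger)$.

Let $\lambda$ be the automorphism of $\mathbf G$ given by twisting with $\mathcal O(-1)$. We claim that
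$$(1-\lambda)[\mathcal O_{W_{j,s}}]=0\quad\text{for every admissible list with }j+s=c-1. \tag{1}$$

We use induction on $j$. Extend the list by a form $G_{s+1}$ of large degree $d$. Multiplication by $G_{s+1}$ is injective on $\mathcal O_{W_{j,s}}$, so
$$(1-\lambda^d)[\mathcal O_{W_{j,s}}]=[\mathcal O_{W_{j,s+1}}].$$
The right side is zero. Indeed, if $j=0$, then $W_{0,c}$ is $c$-general, hence empty as in Step 1. If $j>0$, multiplication by $F_j$ gives
$$[\mathcal O_{W_{j,s+1}}]=(1-\lambda^{\deg F_j})[\mathcal O_{W_{j-1,s+1}}],$$
which vanishes by (1) for $j-1$.

Thus both $1-\lambda^d$ and $1-\lambda^{d+1}$ kill $[\mathcal O_{W_{j,s}}]$ for large $d$. Their difference is $\lambda^d(1-\lambda)$, which proves (1).

Finally, apply (1) to the empty list:
$$[\mathcal O_{\Gamma_i}]=(1-\lambda^{\deg F_c})[\mathcal O_{W_{c-1,0}}]=0.$$
Together with Step 2, this shows that $[A/\mathfrak q]=0$ in $K_0(\mathcal N^{q-1})$. ∎

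### 4.2. Arbitrary regular local rings

Let $R$ be a regular local ring of dimension $d$, and let $M\in\mathcal M^q(R)$ be nonzero. Choose the following data:

* a finite free resolution $E_\bullet$ of $M$;
* a system of parameters $a_1,\dots,a_d$ with $a_1,\dots,a_q\in\operatorname{Ann}M$;
* null-homotopies for multiplication by $a_1,\dots,a_q$ on $E_\bullet$;
* a regular system of parameters $t_1,\dots,t_d$, with equations $t_i^n=\sum_jb_{ij}a_j$.

By Popescu's theorem, these finitely many elements, matrices and identities descend to a regular local ring $A$ essentially of finite type over $\mathbb Z$. After localizing $A$, we may assume that $A\to R$ is local. Let $E^A_\bullet$ be the descended complex. It need not be a resolution.

The $t_i$ are linearly independent in $\mathfrak m_A/\mathfrak m_A^2$, because they are so in $\mathfrak m_R/\mathfrak m_R^2$. They therefore generate an ideal of height $d$ in $A$. This ideal lies in the radical of $(a_1,\dots,a_d)A$, so $a_1,\dots,a_d$ is a regular sequence in $A$ as well as in $R$. Hence $V(a_1,\dots,a_q)$ is $q$-small. The null-homotopies show that every $H_j(E^A_\bullet)$ lies in $\mathcal N^q$.

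Since $A$ is regular, there is a homomorphism
$$K_0(\mathcal N^{q-1})\to K_0(\mathcal M^{q-1}(R)),\qquad[Q]\mapsto\sum_i(-1)^i[\operatorname{Tor}_i^A(Q,R)].$$
By the hyperhomology spectral sequence, it sends $\sum_j(-1)^j[H_j(E^A_\bullet)]$ to $[M]$. The former class is zero by Proposition 4.1. This proves the first assertion of Theorem A.

### 4.3. From sheaves to cycles

We recall the construction of [Be, §3], which applies unchanged to $R$. Quillen's localization sequence [Qu, §7.5] ends with
$$\bigoplus_{\operatorname{ht}\mathfrak q=q-1}\kappa(\mathfrak q)^\times\xrightarrow{\ \partial\ }K_0(\mathcal M^q)\xrightarrow{\ \iota\ }K_0(\mathcal M^{q-1})\xrightarrow{\ c_0^{q-1}\ }Z^{q-1}(R)\to0 .$$
Here $c_0^j$ takes the codimension $j$ cycle of a module. Up to a universal sign,
$$\partial(f/g)=[R/(\mathfrak q,f)]-[R/(\mathfrak q,g)];$$
compare [Be, Lemma 5.2]. So $c_0^q\circ\partial$ is the divisor map, and $c_0^q$ induces a map $\tau:\operatorname{im}\iota\to CH^q(R)$.

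Let $\sigma$ be the section $[\mathfrak q]\mapsto[R/\mathfrak q]$ of $c_0^{q-1}$. The generalized first Chern class is $c_1^{q-1}=\tau\circ(1-\sigma c_0^{q-1})$. For every prime $\mathfrak p$ of height $q$,
$$[\mathfrak p]=c_1^{q-1}\big(\iota[R/\mathfrak p]\big)\quad\text{in }CH^q(R).$$
We have shown that $\iota=0$. Hence $CH^q(R)=0$, and Theorem A is proved. ∎

**Corollary 4.2.** *Let $R$ be a regular local ring with fraction field $F$. Then $c_0^q:K_0(\mathcal M^q(R))\to Z^q(R)$ is an isomorphism for all $q$, and the sequence*
$$K_2(F)\to\bigoplus_{\operatorname{ht}\mathfrak p=1}\kappa(\mathfrak p)^\times\to\bigoplus_{\operatorname{ht}\mathfrak p=2}\mathbb Z\to0$$
*is exact.*

*Proof.* The first assertion follows from the localization sequence and $\iota=0$. Surjectivity on the right says that $CH^2(R)=0$.

Let $\alpha$ be an element of the middle group with divisor zero. Then $\partial\alpha=0$ in $K_0(\mathcal M^2)=Z^2(R)$, so $\alpha$ lifts to $K_1(\mathcal M^1)$. Since $K_1(R)=R^\times$ injects into $K_1(F)$, the boundary map $K_2(F)\to K_1(\mathcal M^1)$ is surjective. ∎

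Li's theorem [Li, Theorem 3.1] states that $0\to K_2(R)\to K_2(F)\to\bigoplus_{\operatorname{ht}\mathfrak p=1}\kappa(\mathfrak p)^\times$ is exact for every regular local ring. Combined with Corollary 4.2, it gives the whole Gersten resolution of $\mathcal K_2$. This yields Bloch's formula $CH^2(X)\cong H^2_{\mathrm{Zar}}(X,\mathcal K_2)$ for every regular Noetherian scheme $X$.

## 5. Proof of Theorem C

We use Fulton's intersection theory over a regular base [Fu, §20.1].

**Part 1.** Each $f:Y\to X$ as in the statement is a regular closed immersion followed by a smooth projection. It therefore has refined Gysin maps $f^!$, with $f^![X]=[Y]$. Refined Gysin maps commute with proper pushforward and with one another [Fu, Theorems 6.2 and 6.4, Proposition 6.6].

Let $g:W\to X$ be a second such morphism, and let $e:Y\times_XW\to X$ be the projection. For $\beta\in CH^*(X)$,
$$f_*f^!g_*g^!\beta=e_*f^!g^!\beta=e_*g^!f^!\beta=g_*g^!f_*f^!\beta .$$
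So the homogeneous operators $f_*f^!$ generate a commutative graded ring $\mathcal A$ of endomorphisms of $CH^*(X)$.

Consider the map $\mathcal A\to CH^*(X)$ given by $a\mapsto a[X]$. It is surjective, by Theorem B applied to the integral closed subschemes of $X$. It is also injective. Indeed, suppose $a[X]=0$. Every class has the form $b[X]$ with $b\in\mathcal A$, and $a(b[X])=b(a[X])=0$.

Transporting the multiplication of $\mathcal A$ gives the required ring structure. It is unique because the classes $f_*[Y]$ generate $CH^*(X)$.

**Part 2.** Let $W_1,\dots,W_r$ be the given subschemes. It suffices to move an integral closed subscheme $Z$ of codimension $q\ge1$.

By Theorem B, choose an integral lci closed subscheme $Y\subset P=\mathbb P^N_X$ that is birational onto $Z$. It has codimension $c=N+q$. Choose an ample line bundle $\mathcal L$ on $P$, and put
$$P^\sharp=P\sqcup\mathbb P^N_{W_1}\sqcup\dots\sqcup\mathbb P^N_{W_r}.$$
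Proposition 3.4 gives
$$[Y]=(-1)^m[Y_m]+\sum_i(-1)^i[\Gamma_i],$$
with $Y_m$ $c$-general. Each $[\Gamma_i]$ represents an integer multiple of $c_1(\mathcal L)^c\cap[P]$.

By Lemma 3.3 and $(\dagger)$, there is a $c$-general intersection of $c$ forms whose degrees are powers of $2$. There is another whose degrees are powers of $3$. An integer combination of these two represents $c_1(\mathcal L)^c\cap[P]$. Thus $[Y]$ is rationally equivalent to a cycle $\beta$ with $c$-general support.

The pushforward of $\beta$ to $X$ is rationally equivalent to $[Z]$. Its support meets each $W_i$ in a subset of codimension at least $c-N=q$ in $W_i$. ∎
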